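\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\C{\mathbf C}
\def\F{\mathbf F}
\def\P{\mathbf P}
\def\X{\mathcal X}
\def\eps{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGaL}{P\Gamma L}
\DeclareMathOperator{\MC}{MC}
\newcommand{\statement}[2]{\medskip\noindent{\sc #1.-} {\it #2}\medskip}

\begin{document}

\begin{center}
{\sc\large Isogenies of odd degree between jacobians\\
of hyperelliptic curves of large genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\section{Introduction}

Let $C$ and $C'$ be complex curves of genus $g\geq 2$, and let $\ell$ be a prime. An $(\ell,\ldots,\ell)$-isogeny is a homomorphism $\varphi:J(C)\to J(C')$ such that $\varphi^\dagger\varphi=\ell$, where $\varphi^\dagger$ is the dual for the canonical polarizations; its kernel is isomorphic to $(\Z/\ell\Z)^g$. When $g\geq 3$, a very general hyperelliptic jacobian is isogenous to no other hyperelliptic jacobian [9]. For $\ell=2$, Mestre [8] has nevertheless found, in each genus, a family of dimension $g+1$ of such isogenies between simple hyperelliptic jacobians.

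For odd $\ell$, no analogue of his theorem appears to be known. Smith has given hyperelliptic families with $\ell=3$ in genus $5$, $6$, $10$ and $12$ [11]; his families of unbounded genus [12] are not hyperelliptic.

\medskip

We construct below such families in every genus for $\ell=3$ and $\ell=5$, and we find all the primes that occur in unbounded genus for jacobians without extra endomorphisms.

Call $(C,C')$ an {\it $\ell$-pair} if both curves are hyperelliptic, their jacobians are related by an $(\ell,\ldots,\ell)$-isogeny, and $\End J(C)=\Z$. The jacobians are then simple, and the curves are not isomorphic. In the moduli space of pairs of hyperelliptic curves of genus $g$ with $(\ell,\ldots,\ell)$-isogenous jacobians, let $d_\ell(g)$ be the largest dimension of a component containing an $\ell$-pair ($-\infty$ if there is none).

\statement{Theorem}{1) There are $\ell$-pairs of arbitrarily large genus if and only if
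$$\ell\in\{2,\,3,\,5,\,7,\,11,\,13,\,19,\,31\}.$$
For any other prime, there is no $\ell$-pair of genus $g\geq 100\ell^2$.

2) There are $3$-pairs and $5$-pairs of every genus $g\geq 2$. One has $d_3(g)\geq\lfloor g/2\rfloor+2$, with equality for $g\geq 900$, and $d_5(g)\geq\lfloor g/3\rfloor+1$ for $g\geq 5$.

3) Let $\ell$ be an odd prime of the list. Then $d_\ell(g)\geq 2g/(\ell+1)$ whenever $g>\ell$ is a multiple of $(\ell+1)/2$, and $d_\ell(g)\leq 2g/(\ell+1)+(\ell+1)^2$ for all $g\geq 100\ell^2$.}

{\sc Remarks.-} 1) For $\ell=3$ and $g=2k+2$, the family is the following. Take two general quartic polynomials $A,B$. Six members of their pencil have a double root; let $\alpha_i,\beta_i$ be the two other roots of the $i$-th one. For half of the $64$ ways of naming these roots, the curves
$$y^2=\prod_{i=1}^6(x-\alpha_i)\prod_{j=1}^k(A-a_jB),\qquad
y^2=\prod_{i=1}^6(x-\beta_i)\prod_{j=1}^k(A-a_jB)$$
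have $(3,\ldots,3)$-isogenous jacobians.

2) In the first assertion, the condition $\End J(C)=\Z$ cannot be replaced by simplicity. We show in 2.8 that, {\it for every prime $\ell\equiv 5$ or $11 \pmod{24}$, there are non-isomorphic hyperelliptic curves of arbitrarily large genus whose jacobians are simple and $(\ell,\ldots,\ell)$-isogenous.}

3) The two permutation representations of $\GL_2(\F_\ell)$ used in 2.1 are those with which de Smit [10] builds number fields having the same zeta function. The covers of genus zero with three branch points that we need are triangular modular curves, studied in [4]. The ``only if'' part uses the list of transitive groups of prime degree, hence the classification of finite simple groups.

\section{Proof}

We write $w$ for the hyperelliptic involution of any of our curves. The {\it index} of a permutation is its degree minus its number of cycles. Existence is proved in 2.1 and 2.2, non-existence in 2.3 to 2.6, and the statements on dimension in 2.7.

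\subsection{The construction}

Let $\ell$ be odd. The quotient of $\GL_2(\F_\ell)$ by the square scalars is an extension of $\PGL_2(\F_\ell)$ by a central group of order $2$, which we write $\{1,w\}$. It acts on the set of non-zero vectors $v\in\F_\ell^2$ modulo squares, and on the set of non-zero linear forms $\xi$ modulo squares. Call $v$ and $\xi$ incident if $\xi(v)$ is a non-zero square. The number of classes $\xi$ incident to both $v$ and $v'$ is $\ell$ if $v'=v$, $0$ if $v'=wv$, and $(\ell-1)/2$ otherwise.

Suppose given generators $\sigma_1,\ldots,\sigma_r$ of $\PGL_2(\F_\ell)$, with product $1$, whose indices on $\P^1(\F_\ell)$ add up to $2\ell$. Take $k\geq 1$ and lifts $\gamma_i$ of the $\sigma_i$ such that $\gamma_1\cdots\gamma_rw^k=1$. For any choice of $r+k$ branch points, Riemann's existence theorem gives two covers $C$ and $C'$ of $\P^1$, whose fibres are the two sets above and whose local monodromies are $\gamma_1,\ldots,\gamma_r,w,\ldots,w$.

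The quotients $C/w$ and $C'/w$ are one and the same cover $f$ of degree $\ell+1$, and it has genus zero. So $C$ and $C'$ are hyperelliptic. Incidence defines a correspondence $\Gamma\subset C\times C'$. By the count above, $\Gamma^t\Gamma$ sends a point $P$ to $\ell P$ plus a sum of divisors $Q+wQ$, and the same holds for $\Gamma\Gamma^t$. Hence $\Gamma$ induces an $(\ell,\ldots,\ell)$-isogeny.

\medskip

Each of our $\sigma_i$ will be unipotent, of index $\ell-1$, or conjugate to ${\rm diag}(u,1)$ with $u$ of order $d$, of index $(\ell-1)(1-1/d)$. The Weierstrass points of $C$ above the $i$-th branch point correspond to the cycles of $\sigma_i$ which lift to a single cycle of $\gamma_i$. If $u$ is not a square, there is exactly one, whichever lift is taken; we use the choice of one such lift to ensure that $\gamma_1\cdots\gamma_rw^k=1$. In the other cases, the unipotent lift or the lift ${\rm diag}(u,1)$ gives none. For $\ell=5$ and $u=-1$, the other lift gives two. Finally, each of the last $k$ branch points gives $\ell+1$. This yields the following genera.
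$$\begin{array}{c|c|c}
\ell&\hbox{orders of the }\sigma_i&g\\ \hline
3&2,2,2,2,2,2&2k+2\\
3&2,3,2,2,2&2k+1\\
5&4,4,2,2&3k,\ 3k+1,\ 3k+2\\
7&2,6,7&4k\\
11&2,5,10&6k\\
13&2,4,12&7k\\
19&2,3,18&10k\\
31&2,3,10&16k
\end{array}$$
In each row the indices add up to $2\ell$. It remains to exhibit the generators.

In $\PGL_2(\F_3)=S_4$, take $(12),(12),(23),(23),(34),(34)$; for the second row, replace the second and third by their product. The first row gives the curves of Remark 1, because ${\rm diag}(-1,1)$ acts with opposite signs on an eigenvector and on the form that kills it.

In $\PGL_2(\F_5)=S_5$, the cycles $(1234)$ and $(1235)$ generate the group. Their product is a $5$-cycle, whose inverse is a product of two double transpositions.

For $\ell=7,11,13,19,31$, take $b,u\in\F_\ell^*$ of orders $(6,1)$, $(5,10)$, $(4,12)$, $(3,18)$, $(3,10)$ respectively, with $u\neq -b^{\pm1}$. Put
$$\sigma_1=\begin{pmatrix}-1&0\\ c&1\end{pmatrix},\qquad
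\sigma_2=\begin{pmatrix}b&1\\ 0&1\end{pmatrix},\qquad \sigma_3=(\sigma_1\sigma_2)^{-1}.$$
The matrix $\sigma_1\sigma_2$ has determinant $-b$ and trace $c+1-b$. As $-bu$ is a square, we can choose $c$ so that its eigenvalues lie in $\F_\ell$ and have ratio $u$. As $u\neq -b^{\pm1}$, the $\sigma_i$ have no common eigenvector. The group they generate is not contained in $\PSL_2(\F_\ell)$, and the orders of $\sigma_2,\sigma_3$ show that it is neither dihedral nor $S_4$. By Dickson's list of subgroups, it is $\PGL_2(\F_\ell)$.

\subsection{Endomorphisms of $J(C)$}

Consider more generally a hyperelliptic curve $C$ and a map $f:C/w\to\P^1$. Let $V$ be the monodromy representation of $C\to\P^1$ on the $w$-odd functions on a fibre. Assume that $V$ has no constituent of dimension $1$, and that some branch point $a$ has monodromy $w$. Choose the coordinate so that $\infty$ is not a branch point, and let $a$ vary. We get a family $C_a:y^2=F(x)(f(x)-a)$.

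The local system $\mathcal H$ formed by the $H^1(C_a,\C)$ is Katz's middle convolution $\MC_{-1}(V_0)$, where $V_0$ is the twist of $V$ by the quadratic character ramified at $a$ and $\infty$. We use the following facts ([7], chapters 2 and 6; [2]). If $U$ is irreducible of rank at least $2$, then $\MC_{-1}(U)$ is irreducible and determines $U$. If $U$ has a local monodromy $\gamma$ of finite order at a finite point, the eigenvalues other than $1$ of the local monodromy of $\MC_{-1}(U)$ there are the $-\lambda$, where $\lambda$ runs, with multiplicity, over the eigenvalues of $\gamma$ other than $\pm1$.

\statement{Lemma 1}{Suppose that at most two local monodromies of $V$ satisfy $\gamma^2\neq 1$. Suppose that at these points, on each constituent of $\mathcal H$, the eigenvalue $1$ has greater multiplicity than any other. Then, for very general $a$, the rank of $\End J(C_a)$ is at most the dimension of the commutant of $V$.}

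Monodromy acts on $\End J(C_a)\otimes\C\subset\End\mathcal H_a$ through a finite group, so unipotent elements act trivially. The loop around $\infty$ also acts trivially, since a quadratic twist of the family has good reduction there. Only the two exceptional points remain, so the action is cyclic. If it is not trivial, an eigenvector gives an isomorphism $\mathcal H_1\otimes\psi\simeq\mathcal H_2$, where $\mathcal H_1,\mathcal H_2$ are constituents of $\mathcal H$ and $\psi$ is a character ramified at both points. This contradicts the hypothesis on multiplicities. So $\End J(C_a)$ lies in the commutant of $\mathcal H$, which has the same dimension as that of $V$.

\medskip

In 2.1, $V$ is irreducible, because any two points of $\P^1(\F_\ell)$ are fixed by an element acting on them with opposite signs. At most two $\gamma_i$ have square different from $1$. Each cycle of $\sigma_i$ contributes an eigenvalue $\pm1$ to $\gamma_i$. Since $2g\geq\ell+1$, the multiplicity of $1$ on $\mathcal H$ is therefore at least the number of cycles of $\sigma_i$. The multiplicity of any other eigenvalue is at most the number of non-trivial cycles, which is smaller. So $\End J(C)=\Z$ for very general branch points.

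For Mestre's curve $y^2=(x-v)(vx-1)\prod(x^2-a_i)$, take $f=x^2$. Then $V$ is the irreducible representation of degree $2$ of the dihedral group of order $8$, and all local monodromies have square $1$. Again $\End J(C)=\Z$.

In genus $2$, a very general curve belongs to an $\ell$-pair for every $\ell$. All the existence statements of the theorem follow.

\subsection{The correspondence attached to an isogeny}

Until the end of 2.6, $(C,C')$ is an $\ell$-pair of genus $g\geq100\ell^2$, with isogeny $\varphi$. Since $\ell$ is squarefree, $\Hom(J(C),J(C'))=\Z\varphi$. Correspondences are taken without fibres among their components, and $\Lambda^-$ denotes the image of $\Lambda$ under $(1,w)$. By the Cauchy--Schwarz inequality, an irreducible correspondence of degrees $d,d'$ acts on holomorphic forms with $L^2$ norm at most $\sqrt{dd'}$.

\statement{Lemma 2}{Let $\Lambda=\sum m_i\Lambda_i$ be a correspondence between two hyperelliptic curves of genus $g$, with $\Lambda_i$ effective of degree $d_i$ over the first. If $\sum|m_i|d_i\leq g$ and $\Lambda$ induces $0$ on the jacobians, then $\Lambda^-=\Lambda$.}

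Replacing $-\Lambda_i$ by $\Lambda_i^-$, we may assume $\Lambda$ effective. The divisors $\Lambda(P)$ then lie in one complete linear system of degree at most $g$, and have no point in common. Such a system is a multiple of the $g^1_2$, whence the lemma.

\statement{Proposition}{The isogeny $\varphi$ is induced by an irreducible curve $\Gamma\neq\Gamma^-$, stable under $(w,w)$, of degree at most $\ell$ over $C$ and over $C'$.}

\noindent 1) {\it Jumps of $h^0$.} Let $W_1,\ldots,W_{2g+2}$ be the Weierstrass points of $C$. For a theta characteristic $\theta$ of $C'$, let $L$ be a line bundle on $C\times C'$ whose restriction to $P\times C'$ is $\theta+\varphi(P-W_1)$, and which has degree $0$ on the curves $C\times Q$. Let $h(\theta)$ be the generic value of $h^0(L|_{P\times C'})$, and $h_i(\theta)\geq h(\theta)$ its value at $W_i$.

Let $R^0,R^1$ be the direct images of $L$ on $C$. Since $L^2=-2\ell g$, Grothendieck--Riemann--Roch gives $\deg R^1-\deg R^0=\ell g$. Twisting $L$ down or up by $g$ curves $C\times Q_j$ shows that $R^0$ is a subsheaf, and $R^1$ a quotient, of a direct sum of line bundles of degree $0$. So $\deg R^0\leq0\leq\deg(R^1/{\rm torsion})$, and the torsion of $R^1$ has length at most $\ell g$. Hence
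\begin{equation}\label{jump}
\sum_{i=1}^{2g+2}\bigl(h_i(\theta)-h(\theta)\bigr)\leq\ell g.
\end{equation}

\noindent 2) {\it Averaging over $\theta$.} The theta characteristics of $C'$ correspond to the vectors $s\in\{\pm1\}^{2g+2}$ with sum divisible by $4$, taken up to sign, and $h^0=|\sum s_j|/4$. Adding the $2$-torsion point $\varphi(W_i-W_1)$ changes the signs in a fixed set of $m_i$ coordinates, where $m_i$ is even and may be taken at most $g+1$.

Choose $\theta$ uniformly at random. The mean of $h_i$ does not depend on $i$, so by (\ref{jump}) the mean of $h_i-h$ is less than $\ell/2$. The mean of $|h_i-h_1|$ is thus less than $\ell$. Suppose $m_i>0$, and let $Y$ and $Y'$ be the sums of the $s_j$ over the $m_i$ coordinates and over the others. Then $2|h_i-h_1|=\min(|Y|,|Y'|)$.

Each of $Y,Y'$ is even, and is a sum of at least $m_i$ independent signs. So it takes any given value with probability at most $\rho=(\pi m_i/2)^{-1/2}$. Therefore
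$$2\ell>{\bf E}\min(|Y|,|Y'|)\geq2\sum_{j=1}^{2\ell}\bigl(1-2(2j-1)\rho\bigr)=4\ell-16\ell^2\rho.$$
It follows that $m=\max m_i$ is less than $41\ell^2$.

Now take $\theta=(g-1)W'$, with $W'$ a Weierstrass point of $C'$. Then $h_1\geq g/2$, so $h_i\geq(g-m)/2$ for all $i$, and (\ref{jump}) gives $h>(g-m-\ell)/2$. For generic $P$, the system $|\theta+\varphi(P-W_1)|$ is the sum of $(h-1)g^1_2$ and of a fixed divisor containing no pair $Q+wQ$. This divisor has degree $g+1-2h\leq42\ell^2$. Removing its constant part, we obtain an effective correspondence $\Gamma$ which induces $\varphi$, has degree $d\leq42\ell^2$ over $C$, and has no component in common with $\Gamma^-$. Lemma 2, applied to $\Gamma-(w,w)\Gamma$, shows that $(w,w)\Gamma=\Gamma$.

\medskip

\noindent 3) {\it The degrees.} Let $d'$ be the degree of $\Gamma$ over $C'$. The scheme $\Gamma\cap\Gamma^-$ contains the intersection of $\Gamma$ with the fixed locus of $(1,w)$. Hence
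$$(2g+2)d'\leq\Gamma\cdot\Gamma^-=2dd'+2\ell g,$$
that is, $d'(g+1-d)\leq\ell g$. As $\Gamma^-=(w,1)\Gamma$, we also have $d(g+1-d')\leq\ell g$. These two inequalities give in turn $d'<2\ell$, $d\leq\ell$ and $d'\leq\ell$.

Finally, a component $\Lambda$ of $\Gamma$ induces $j\varphi$ for an integer $j$, and $j^2\leq\ell$ by the bound on norms. Lemma 2 gives $\Lambda-\Lambda^-=j(\Gamma-\Gamma^-)$, so $\Gamma=\Lambda$. This proves the proposition.

\subsection{The graph of the correspondence}

Let $S$ be the image of $\Gamma$ in $C/w\times C'/w=\P^1\times\P^1$, and $\Omega$ an algebraically closed field of transcendence degree $1$ over $\C$. The non-constant points $(x,z)\in S(\Omega)$ are the edges of a bipartite graph. Fix a connected component of it. Write $\X$ for its set of vertices $x$ of the first kind, $n=|\X|$, and $N(x)$, $N(z)$ for the sets of neighbours.

Choose a point $P_x\in C(\Omega)$ above each $x$, and a point $Q_z\in C'(\Omega)$ above each $z$. Put $M_{xz}=1$ if $(P_x,Q_z)\in\Gamma$, $M_{xz}=-1$ if $(P_x,Q_z)\in\Gamma^-$, and $M_{xz}=0$ otherwise. With $\Delta$ the diagonal, Lemma 2 applied to $\Gamma^t\Gamma-\ell\Delta$ and to $\Gamma\Gamma^t-\ell\Delta$ gives
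\begin{equation}\label{orth}
MM^t=\ell,\qquad M^tM=\ell.
\end{equation}
In particular every vertex has exactly $\ell$ neighbours.

Let $G$ be the group induced on the component by its stabilizer in $\Aut(\Omega/\C)$. It is transitive on edges, since $S$ is irreducible. Each element of $G$ lifts to a signed permutation of the vertices preserving $M$. By connectedness, the lift is unique up to a global sign. Let $\widetilde G$ be the group of all these lifts. If an element of $G$ fixes $x$ and $x'$, the product of the signs of a lift at $x$ and $x'$ is well defined. This gives a character $\eps_{xx'}$ of the stabilizer $G_{xx'}$.

\statement{Lemma 3}{The stabilizer of a vertex acts faithfully on its neighbours.}

Let $K_x$ be the kernel of the action of $G_x$ on $N(x)$, and let $z\in N(x)$. The group $K_x$ is normal in $G_{xz}$. By Burnside's theorem, a transitive group of prime degree is doubly transitive or contained in the affine group of $\F_\ell$. In both cases the orbits of $K_x$ on $N(z)-\{x\}$ have a common length $o$, which does not depend on the edge.

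Take $z'$ at distance $2$ from $z$. By (\ref{orth}), the function $x\mapsto M_{xz}M_{xz'}$ on $N(z)$ takes the value $1$ at some $x_1$ and $-1$ at some $x_2$. It is invariant under $K_{x_1}$ and $K_{x_2}$. The number of points where it equals $1$ is thus congruent both to $1$ and to $0$ modulo $o$. So $o=1$ and $K_x\subset K_z$. By symmetry and connectedness, $K_x=1$.

\medskip

Fix an edge $(x,z)$, and put $H=G_x$ and $E=G_{xz}$. By Lemma 3, the vertices generate a finite Galois extension of $\C(x)$ with group $H$. It is the function field of a curve $X$ on which $G$ acts faithfully, with $X/H=\P^1$ and $X/E$ birational to $S$.

When $G$ is finite, let $d_i$ be the orders of the local monodromies of $X\to X/G=\P^1$, and put
$$\mu=-2+\sum(1-1/d_i)=(2g_X-2)/|G|.$$
Recall that if $\mu>0$ then $\mu\geq1/24$, except for the orders $(2,3,7)$, where $\mu=1/42$. Recall also that a permutation of order $d$, whose non-trivial powers all move at least $m$ points, has index at least $m(1-1/d)$.

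\statement{Lemma 4}{If $H$ is solvable, $\eps_{xx'}$ is non-trivial for all $x'\neq x$ in $\X$.}

Otherwise $(P_x,P_{x'})$ is the generic point of a curve $\Lambda\subset C\times C$ different from $\Lambda^-$, $\Delta$ and $\Delta^-$, whose degrees are at most $|H|<\ell^2$. It induces an integer $j$ with $|j|<\ell^2$, and $\Lambda-j\Delta$ contradicts Lemma 2.

\subsection{The case where $H$ is solvable}

We assume $\ell\geq17$, and show that $\ell$ is $19$ or $31$.

Here $H=\Pi\rtimes E$, with $\Pi$ of order $\ell$ and $E\subset\F_\ell^*$. By Lemma 4, $E$ contains an involution $\iota$. Let $\Phi$ be the set of fixed points of $\iota$ in $\X$. The centralizer of $\iota$ in $G$ is transitive on $\Phi$, and the stabilizer $E_y$ of $y\in\Phi$ in it is cyclic of order $|E|$. For distinct $y,y'\in\Phi$, the group $G_{yy'}$ is $E_y\cap E_{y'}$, or its extension by a group of order $\ell$. So $\eps_{yy'}$ is non-trivial on the Sylow $2$-subgroup of $E_y\cap E_{y'}$.

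\medskip

\noindent 1) {\it The number $|\Phi|$ divides $8$.} Let $T_i(y)$ be the subgroup of index $2^i$ in the Sylow $2$-subgroup of $E_y$. Let $\Phi_i(y)$ be the set of $y'\in\Phi$ with $T_i(y')=T_i(y)$; it is the fixed set of $T_i(y)$ in $\Phi$. Put $\Phi_{-1}(y)=\{y\}$. We obtain nested partitions of $\Phi$, each into classes of equal size, and the last one has a single class.

If two points of $\Phi_i(y)$ lie in different classes of level $i-1$, a generator of $T_i(y)$ has opposite signs at these points. So each class of level $i$ contains at most two classes of level $i-1$. If it contains two, $T_0(y)$ has an orbit of length $2^i$ in $\Phi_i(y)-\Phi_{i-1}(y)$, which has at most $2^i$ elements. In that case all the lower levels also split in two, and a generator of $T_0(y)$ has cycles of lengths $1,1,2,\ldots,2^i$ on $\Phi_i(y)$. Thus $|\Phi|$ is a power of $2$, and the centralizer of $\iota$ acts on $\Phi$ through a $2$-group.

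Suppose $|\Phi|\geq16$. Write $\Phi_2(x)=A\cup B$, with $A=\Phi_1(x)$ and $B=\Phi_1(y)$, and take $y'\in\Phi_3(x)-\Phi_2(x)$. Let $\gamma,\delta,\eta$ generate $T_0(x),T_0(y),T_0(y')$. Then $\gamma$ is a transposition on $A$ and a $4$-cycle on $B$; for $\delta$ it is the reverse; and $\eta^2$ is a $4$-cycle on both. Since $\delta$ is transitive on $A$, $\eta^2$ acts on $\Phi$ as some $\delta^i\gamma^j$. A $4$-cycle on $A$ is odd and exchanges the two classes of level $0$, so $i$ is odd and $j$ is even. On $B$ we find the opposite, a contradiction.

\medskip

\noindent 2) {\it The Sylow $\ell$-subgroups.} Every $G_{xx'}$ has even order. So a point of $\X$ fixed by $\Pi$, or by a non-trivial element of $E$, lies in $\Phi$. In particular, no non-trivial element of $G$ has more than $|\Phi|$ fixed points in $\X$.

The fixed points of $\Pi$ in $\X$ form a block of imprimitivity, so their number $a$ divides $|\Phi|$. Any other point is fixed by exactly one of the $\ell$ involutions of $H$. Hence $n=a+\ell(|\Phi|-a)$. It follows that $G$ is finite, that $\Pi$ is a Sylow subgroup, and that the number of its conjugates is
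$$n/a=1+r\ell,\qquad r=|\Phi|/a-1\in\{1,3,7\}.$$
The value $r=0$ is excluded because $n\geq\ell$. Moreover, by Lemma 4, the representation of $\widetilde G$ on $\C^\X$ has only scalars in its commutant, so it is irreducible.

Suppose $r>1$. We use a theorem of M. Hall ([5], Theorem 3.1): if a finite group has $1+r\ell$ Sylow $\ell$-subgroups, with $1<r<(\ell+3)/2$, then $1+r\ell$ is a prime power, or $\ell$ is a Fermat prime and $r=(\ell-3)/2$. Now $1+3\ell$ is a power of $2$ only for the prime $\ell=5$, and $1+7\ell$ only for $\ell=73$. So $r=7$, $a=1$, and $\ell$ is $73$ or $17$.

If $\ell=73$, then $n=512$. The Riemann--Hurwitz formula for $X/H\to X/G$ gives $2n-2\geq(n-8)(2+\mu)$, so $\mu\leq1/36$. As $7$ does not divide $|G|$, we get $\mu\leq0$, and $X$ has genus at most $1$. But then $\Pi$ is normal in $G$, which is false.

If $\ell=17$, then $n=120$, and $|G|$ divides $2^7\cdot3\cdot5\cdot17$. Since $120$ is not a product of prime powers congruent to $1$ modulo $17$, $G$ is not $17$-solvable [5]. So it has a non-abelian composition factor of order divisible by $17$, which can only be $\PSL_2(\F_{16})$. The other factors have total order at most $8$. As $a=1$, $\Pi$ is its own centralizer, so $G$ has no non-trivial normal subgroup of order at most $8$. Hence $\PSL_2(\F_{16})\subset G\subset\PGaL_2(\F_{16})$. The group $\PSL_2(\F_{16})$ has trivial Schur multiplier and irreducible degrees at most $17$. So those of $\widetilde G$ are at most $68<n$, a contradiction.

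\medskip

\noindent 3) {\it The case $r=1$.} Let $R$ be the kernel of the action of $G$ on the $\ell+1$ conjugates of $\Pi$. It centralizes them, so $R\cap H=1$ and $|R|\leq a$. The group $G/R$ is doubly transitive, only its identity fixes three points, and $\iota$ fixes exactly two. The last property rules out a regular normal subgroup. By the classification of Zassenhaus groups ([6], chapter XI), $G/R$ is $\PSL_2(\F_\ell)$ or $\PGL_2(\F_\ell)$, acting on $\P^1(\F_\ell)$.

Suppose it is $\PSL_2(\F_\ell)$. The elements of order $\ell$ of $\widetilde G$ generate a perfect central extension of $\PSL_2(\F_\ell)$, that is, a quotient of $\SL_2(\F_\ell)$. This subgroup and the inverse image of $R$ commute, and together they generate $\widetilde G$. By irreducibility, $a(\ell+1)=n\leq\sqrt a\,(\ell+1)$. So $a=1$ and $\X=\P^1(\F_\ell)$. But ${\rm diag}(u,u^{-1})$ is conjugated to its inverse by an element exchanging $0$ and $\infty$, so it has the same sign at these two points. This contradicts Lemma 4.

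Therefore $X/N_G(\Pi)\to X/G$ is a cover of genus zero and degree $\ell+1$, with monodromy $\PGL_2(\F_\ell)$. A local monodromy of order $d_i$ has $1+e_i$ fixed points, where $e_i\in\{-1,0,1\}$ and $d_i$ divides $\ell-e_i$. Its index is $(\ell-e_i)(1-1/d_i)$. The indices add up to $2\ell$, so
\begin{equation}\label{rh}
\ell\mu=\sum e_i(1-1/d_i)\leq2+\mu.
\end{equation}
Since $X$ has genus at least $2$, we get $0<\mu\leq2/(\ell-1)\leq1/8$. At least two local monodromies are odd permutations, hence of even order. The orders are thus $(2,3,d)$ with $d$ even and $8\leq d\leq24$, or $(2,4,d)$ with $5\leq d\leq8$. The solutions of (\ref{rh}) with $\ell\geq17$ prime and $d_i\mid\ell-e_i$ are the following.
$$\begin{array}{c|ccccc}
\ell&17&17&19&31&41\\ \hline
\hbox{orders}&2,3,8&2,4,8&2,3,18&2,3,10&2,4,5\\
\hbox{indices}&8,12,14&8,12,14&9,12,17&15,20,27&20,30,32
\end{array}$$
Odd permutations occur only for $\ell=19$ and $\ell=31$.

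\subsection{The case where $H$ is not solvable}

We assume $\ell\geq17$ and $\ell\neq31$, and reach a contradiction.

By the classification of doubly transitive groups ([3], sections 3.5 and 7.7), $H$ is $A_\ell$, $S_\ell$ or $M_{23}$, or else $\PGL_d(\F_q)\subset H\subset\PGaL_d(\F_q)$ with $N(x)=\P^{d-1}(\F_q)$. In the last case $d$ is prime, and $q$ is even if $d=2$; the elations with centre $z$ form the unique minimal normal subgroup $U$ of $E$, and $q$ is the largest power of the characteristic dividing $\ell-1$. So $E$ and $\ell$ determine the socle of $H$, and $G_z$ is of the same kind as $H$.

The curve $X$ has genus at least $2$, so $G$ is finite. Let $m$ be the least number of points of $N(x)$ moved by a non-trivial element of $H$. The curve $S$ has genus at most $(\ell-1)^2$, so the total ramification of $X/E\to X/H$ is at most $2\ell(\ell-1)$. The Riemann--Hurwitz formula for $X\to X/H$ then gives
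\begin{equation}\label{size}
n\mu<\frac{2\ell(\ell-1)}m,\qquad\hbox{hence}\qquad n<\frac{84\,\ell(\ell-1)}m.
\end{equation}
In the projective case we have $m\geq q^{d-1}-q$.

\medskip

\noindent 1) {\it Two vertices at distance $2$ have exactly two common neighbours.} Let $x'\in N(z)-\{x\}$. The function $u(z')=M_{xz'}M_{x'z'}$ on $N(x)$ has sum zero. It is invariant under the stabilizer $D$ of $x'$ in $E$, which has index $\ell-1$. For $A_\ell$, $S_\ell$ and $M_{23}$, such a subgroup fixes a second point of $N(x)$ and is transitive on the rest, which proves the claim.

In the projective case, the action on $N(z)$ shows that $D\cap U$ is an $\F_q$-hyperplane of $U$, with normalizer $DU$ in $E$. Its being a hyperplane does not depend on whether we use $N(z)$ or $N(x)$: this is clear if $d=2$ or $q$ is prime, and otherwise $\F_q$ is the commutant on $U$ of the last derived subgroup of $E$. So $DU$ is the stabilizer in $E$ of a line $\lambda\subset N(x)$ through $z$, and $D$ is transitive outside $\lambda$. Since $u$ has sum zero, it vanishes there.

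As $D$ has index $q$ in $DU$, its image in the group of the affine line $\lambda-\{z\}$ contains a conjugate of $\F_q^*$. So $u$ is constant on $q-1$ points of this affine line, which proves the claim if $q\neq3$. If $q=3$, the support of $u$ has at most four points, so $n>\ell(\ell-1)/4$ and $m<336$ by (\ref{size}). This is impossible, since then $d\geq7$. The same argument applies to vertices of the second kind.

\medskip

\noindent 2) {\it The vertices at distance $3$.} The vertices at distance $2$ from $x$ now correspond to the pairs $\{a,b\}\subset N(x)$. Normalize the signs so that $M_{xa}=1$ on $N(x)$. For $v$ at distance $3$ from $x$, put $v(a,b)=M_{\{a,b\},a}M_{\{a,b\},v}$. By (\ref{orth}), $v(b,a)=-v(a,b)$ and $\sum_bv(a,b)=0$, and this sum has $0$ or $2$ non-zero terms.

We may therefore view $v$ as a union of disjoint oriented cycles in $N(x)$, of length at least $3$. Let $s_v$ be the successor map on its support. Any path $(a,b,c)$ of three distinct points lies, in one direction or the other, in exactly one $v$, namely the second common neighbour of $\{a,b\}$ and $\{b,c\}$. The stabilizer $H_{abc}$ then commutes with $s_v$.

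\medskip

\noindent 3) {\it The projective case with $d\geq3$.} Since $n>\ell(\ell-1)/2$, (\ref{size}) gives $q^{d-1}-q<168$. This leaves $\P^2(\F_8)$, with $\ell=73$, and $\P^6(\F_2)$, with $\ell=127$. Take $a,b,c$ not collinear, and let $v$ contain the path $(a,b,c)$.

For $\ell=73$, $H_{abc}$ contains a torus of order $49$. It fixes only $a,b,c$, and its four other orbits have distinct stabilizers. So $abc$ is a cycle of $v$, and any other cycle has length $7$. Distinct triangles thus give distinct vertices $v$, and $n\geq73\cdot72\cdot64/6$.

For $\ell=127$, suppose that the support of $v$ contains a point $y$ outside the span of $a,b,c$. Then $s_v(y)$ has the same stabilizer as $y$ in $H_{abc}$, so it differs from $y$ by a vector of that span. Some element of $H_{abc}$ exchanges $y$ and $s_v(y)$, whence $s_v^2(y)=y$, which is impossible. So $v$ has at most $7$ points and contains at most $14$ paths, and $n\geq127\cdot126\cdot124/14$.

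Both bounds contradict (\ref{size}).

\medskip

\noindent 4) {\it In the remaining cases all cycles are triangles.} For $A_\ell$, $S_\ell$ and $M_{23}$, this holds because $H_{abc}$ fixes no fourth point.

Suppose $H\supset\PGL_2(\F_q)$, with $q$ even. This subgroup is sharply triply transitive. So it permutes the $v$ transitively, and the stabilizer $W$ of $v$ in it is simply transitive on the paths of $v$. The subgroup $W^+$ preserving the orientation is simply transitive on the support, of size $N$ say. Each point of the support is fixed by an involution of $W-W^+$, which fixes no other point. Hence $N$ is odd, $W-W^+$ consists of involutions, and $W^+$ is abelian, therefore cyclic. In a suitable coordinate over $\F_{q^2}$, the support is the group of $N$-th roots of unity, and $s_v$ is multiplication by one of them, $\zeta$.

By (\ref{orth}), $\sum_vv(a,b)v(c,d)=0$ for any four distinct points. Sum this over the quadruples with a given cross-ratio $(a-c)(b-d)/(a-d)(b-c)$. We find that the set of cross-ratios of pairs of disjoint oriented edges of $v$ is stable under inversion. For the edges $(1,\zeta)$ and $(y,y\zeta)$, the cross-ratio is $t/(t+t_0)$, where $t=y+y^{-1}$ and $t_0=\zeta+\zeta^{-1}$. So the set $\{y+y^{-1}:y^N=1\}$ is stable under translation by $t_0$, and the sum of its elements is $0$ or $t_0$. But this sum is $\sum_{y\neq1}y=1$. Thus $t_0=1$ and $\zeta^3=1$, as claimed.

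\medskip

\noindent 5) {\it The graph is a quotient of a cube.} This argument is classical (cf. [1], section 4.3). Fill each $4$-cycle with a square. Taking opposite sides in squares identifies the edges issuing from the two ends of any edge. By 4), going round a square gives the identity. The edges of the universal cover can thus be coloured with $\ell$ colours, distinct at each vertex and equal on opposite sides of a square. The colours define commuting involutions of the vertex set, so the universal cover is the $2$-skeleton of the cube $\F_2^\ell$.

The group $G$ lifts to a subgroup of $\F_2^\ell\rtimes S_\ell$ which normalizes the group $K$ of the covering. As $K$ acts freely on vertices, it is a $2$-group. Its image in $S_\ell$ is normalized by a transitive group, so it is trivial. Hence $K$ is a proper $H$-submodule of the vectors of even weight, and $n=2^{\ell-1}/|K|$.

For $A_\ell$ and $\PGL_2(\F_q)$, the module of vectors of even weight is irreducible; in the second case it is the Steinberg module. So $n=2^{\ell-1}>42\ell(\ell-1)$, against (\ref{size}).

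For $M_{23}$ we have $m=16$, and $n$ is a power of $2^{11}$ because $2$ has order $11$ modulo $23$. Then (\ref{size}) forces $n=2^{11}$ and $\mu<1/24$, so the orders are $(2,3,7)$. The image of $G$ in $S_{23}$ preserves $K$, so it is $M_{23}$. But its elements of orders $2,3,7$ have indices $8,12,18$, whose sum is less than the $44$ required by transitivity.

This completes the proof of the first assertion of the theorem.

\subsection{Dimension in the moduli space}

\noindent 1) {\it Lower bounds.} The covers of 2.1 depend on $r+k-3$ parameters. For $g\geq\ell$, we show that a given curve $C$ arises from only countably many of them.

There are countably many choices for $C'$ and $\varphi$. The divisor $2\Gamma(P)$ is equivalent to $\varphi(P-wP)+\ell g^1_2$. Moreover $\Gamma(P)$ is alone in its linear system, as it has degree $\ell\leq g$ and generically contains no pair $Q+wQ$. So $\varphi$ leaves finitely many choices for $\Gamma$. Finally, $\Gamma^t\Gamma$ determines the fibres of $f$, hence the cover.

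Thus $d_\ell(g)\geq r+k-3$ for each row of the table. Together with $d_3(2)=3$, this gives all the lower bounds.

\medskip

\noindent 2) {\it The general upper bound.} Let $\ell$ be odd and $g\geq100\ell^2$. A point generic over $\overline\Q$ of a component containing an $\ell$-pair is again an $\ell$-pair, say $y^2=F(x)$ and $y'^2=F'(z)$. Let $k_0$ be the algebraic closure of the field of definition of $S$. Its transcendence degree is less than $(\ell+1)^2$.

The function $yy'$ on $\Gamma$ descends to $S$, so $F(x)F'(z)$ is a square on $S$. Let $b$ be a root of $F$ not in $k_0$. Both projections of $S$ are \'etale at the points not defined over $k_0$. So the neighbours of $b$ for $S$ are roots of $F'$, their neighbours are roots of $F$, and so on. We have $n\geq\ell+1$, since otherwise two rows of $M$ would share an odd number $\ell$ of columns, against (\ref{orth}). Hence at least $\ell+1$ roots of $F$ are algebraic over $k_0(b)$ and not in $k_0$.

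The roots of $F$ therefore generate a field of transcendence degree at most $(2g+2)/(\ell+1)$ over $k_0$. As $C$ determines $C'$ up to finitely many choices, the bound follows.

\medskip

\noindent 3) {\it The case $\ell=3$.} Let $g\geq900$. By (\ref{orth}), two vertices at distance $2$ have exactly two common neighbours, so the graph is the ordinary cube. By Lemma 4, $G=S_4$. The local monodromies of $C\to X/G$ lie in $\widetilde G$.

Let $f:X/H\to X/G$, which has degree $4$, have $r\leq6$ critical values. An unramified fibre of $f$ consists of branch points of $C$ or contains none; let $k$ be the number of fibres of the first kind. The curve depends on at most $r+k-3$ parameters. By Lemma 4, a fibre whose monodromy is a transposition contains a branch point of $C$. So $2g+2-4k$ is at least $6$ if $r=6$, at least $4$ if $r=5$, and at least $0$ if $r\leq4$. In each case $r+k-3\leq g/2+2$. The theorem is proved.

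\subsection{Simple jacobians}

We now prove Remark 2. Take the Clifford algebra over $\Q$ with anticommuting generators $e_1,\ldots,e_5$ of square $1$. Let $\widetilde G$ be the group generated by the right multiplications by even monomials, and by $S_2\times S_3$ permuting the $e_i$. It acts on the $32$ signed even monomials, and on the $32$ signed odd ones; we put $w=-1$.

The group of even subsets of $\{1,\ldots,5\}$ is the direct sum of the subgroup generated by $\{1,3,4,5\}$ and $\{2,3,4,5\}$, and of the even subsets of $\{3,4,5\}$. So $\widetilde G/\{\pm1\}=D\times S_4$, with $D$ dihedral of order $8$. Its two actions of degree $16$ have the same stabilizer $S_2\times S_3$, and are the product of the actions of degree $4$ of $D$ and $S_4$.

This action is the monodromy of a cover of genus zero. Let $p$ be a general quartic polynomial, with critical values $t_1,t_2,t_3$, and let $c^2=t_2-t_1$. The covers $t=p(b)$ and $t=t_1+(a^2+c)^2$ have groups $S_4$ and $D$. Their Galois closures are disjoint, since only the first is ramified at $t_3$. The curve $u^2=p(b)-t_1$ is rational, and $u-c$ has on it two double poles, one double zero and two simple zeros. So the fibre product, given by $a^2=u-c$, is rational.

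Lift the local monodromies to $\widetilde G$ and add $k$ branch points with monodromy $w$, as in 2.1. We obtain two hyperelliptic curves $C,C'$, whose genus grows with $k$. Put $s_2=e_1+e_2$ and $s_3=e_3+e_4+e_5$. For integers $\alpha,\beta$, left multiplication by $\alpha s_2+\beta s_3$ is symmetric and commutes with $\widetilde G$. It therefore defines a homomorphism $\varphi:J(C)\to J(C')$ with
$$\varphi^\dagger\varphi=(\alpha s_2+\beta s_3)^2=2\alpha^2+3\beta^2.$$
This form represents every prime congruent to $5$ or $11$ modulo $24$.

The commutant of $\widetilde G$ on the even part consists of the left multiplications by even elements invariant under $S_2\times S_3$. So it is $\Q(s_2s_3)=\Q(\sqrt{-6})$. There is no constituent of dimension $1$, because $-1$ is a commutator. The local monodromies at $t_2$ and $t_3$ lift involutions with fixed points, so they have square $1$. Only $t_1$ and $\infty$ remain, and the condition on multiplicities in Lemma 1 holds there for large $k$.

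Hence $\End J(C)\otimes\Q=\Q(\sqrt{-6})$ for very general branch points, and $J(C)$ is simple. An isomorphism $C\simeq C'$ would give a rational solution of $2\alpha^2+3\beta^2=1$, and there is none in $\Q_3$.

\bigskip

{\sc References}

\medskip

[1] A. E. Brouwer, A. M. Cohen and A. Neumaier. {\it Distance-regular graphs}. Springer, 1989.

\medskip

[2] M. Dettweiler and S. Reiter. {\it An algorithm of Katz and its application to the inverse Galois problem}. J. Symbolic Comput. 30, 2000, 761-798; and {\it On the middle convolution}, arXiv:math/0305311.

\medskip

[3] J. D. Dixon and B. Mortimer. {\it Permutation groups}. Springer, 1996.

\medskip

[4] J. Duque-Rosero and J. Voight. {\it Triangular modular curves of low genus}. arXiv:2203.08593.

\medskip

[5] M. Hall. {\it On the number of Sylow subgroups in a finite group}. J. Algebra 7, 1967, 363-371.

\medskip

[6] B. Huppert and N. Blackburn. {\it Finite groups III}. Springer, 1982.

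\medskip

[7] N. M. Katz. {\it Rigid local systems}. Annals of Math. Studies 139, Princeton, 1996.

\medskip

[8] J.-F. Mestre. {\it Couples de jacobiennes isog\`enes de courbes hyperelliptiques de genre arbitraire}. arXiv:0902.3470.

\medskip

[9] J. C. Naranjo and G. P. Pirola. {\it Hyperelliptic Jacobians and isogenies}. arXiv:1705.10154.

\medskip

[10] B. de Smit. {\it Generating arithmetically equivalent number fields with elliptic curves}. Lecture Notes in Comput. Sci. 1423, 1998, 392-399.

\medskip

[11] B. Smith. {\it Families of explicit isogenies of hyperelliptic Jacobians}. arXiv:0909.5406.

\medskip

[12] B. Smith. {\it Families of explicitly isogenous Jacobians of variable-separated curves}. arXiv:1009.1610.

\end{document}
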